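# Berger's conjecture and the min–max characterization of Zoll metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Berger's conjecture: on a closed simply connected Riemannian manifold all of whose geodesics are closed, all prime geodesics have the same length. This was previously known for spheres. As a consequence, we remove the spin hypothesis from the min–max characterization of Zoll metrics of Mazzucchelli and Suhr. We also show that, on any closed simply connected manifold, a single coincidence of suitable min–max values, in any degree, forces the metric to be Zoll.

## 1. Introduction

Let $M$ be a closed manifold of dimension $n\ge2$. A smooth Riemannian metric on $M$ is *Besse* if all its geodesics are closed. It is *Zoll* if, in addition, all prime closed geodesics have the same length, and *simple Zoll* if they are also embedded.

### Previous results

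Mazzucchelli and Suhr [MS, Theorem 1.2] characterized Zoll metrics by the equality of two specific min–max values of the energy. They assume that $M$ is simply connected and spin, and that it admits a simple Zoll metric. The spin hypothesis excludes $\mathbb{CP}^2,\mathbb{CP}^4,\dots$

Ginzburg, Gürel and Mazzucchelli [GGM, §1.3] proved an $S^1$-equivariant version for simply connected spin manifolds admitting a Zoll metric. They define a sequence of pairs of min–max values and show that equality in the first pair characterizes Zoll metrics. On $S^n$ with $n\neq3$, equality in any one pair suffices.

They point out that this last statement would hold in general if *Berger's conjecture* were true. The conjecture says that a simply connected Besse manifold is Zoll. It was proved for $S^2$ by Gromoll and Grove [GG], for topological spheres of dimension at least four by Radeschi and Wilking [RW], and recently for $S^3$ by Dittmer [D]. To our knowledge it has remained open in all other cases, including $\mathbb{CP}^m$ and $\mathbb{HP}^m$ for $m\geq 2$ and the Cayley plane.

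### New results

**Theorem A.** *Every Besse metric on a closed simply connected manifold is Zoll.*

Let $\Lambda=H^1(\mathbb R/\mathbb Z,M)$, let $E(\gamma)=\int_0^1|\dot\gamma|_g^2$, and put $\Lambda^{<t}=\{E<t^2\}$. We identify $M$ with the constant loops. For $0\ne\kappa\in H^*_{S^1}(\Lambda,M;\mathbb Q)$ set
$$c_g(\kappa)=\inf\{t>0:\ \kappa\neq0\text{ in }H^*_{S^1}(\Lambda^{<t},M;\mathbb Q)\}.$$
Let $u$ generate $H^2(BS^1;\mathbb Q)$.

**Theorem B.** *For any closed simply connected Riemannian manifold $(M,g)$ of dimension $n\ge2$, the following are equivalent.*

1. *The metric $g$ is Zoll.*
2. *A nonzero class $\kappa$ of the lowest possible degree satisfies $u^{n-1}\kappa\ne0$ and $c_g(\kappa)=c_g(u^{n-1}\kappa)$.*
3. *Some class $\kappa$, of any degree, satisfies $u^{n-1}\kappa\ne0$ and $c_g(\kappa)=c_g(u^{n-1}\kappa)$.*

*The common value in (2) is the length of the prime geodesics.*

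No spin structure or reference Zoll metric is assumed. Taking for $\kappa$ the lower class of any pair in [GGM] gives the extension anticipated there.

Next we use the notation of [MS]. The classes $j^*\alpha$ and $\omega\smile j^*\alpha$ live on their finite-dimensional loop space $\Upsilon_{\delta,k}M$, with $\delta$ small and $k$ large. We write $c^\Upsilon_g$ for their min–max values of the energy.

**Corollary C.** *Let $M$ be closed and simply connected, not necessarily spin, and suppose it admits a simple Zoll metric. A metric $g$ satisfies $c^\Upsilon_g(j^*\alpha)=c^\Upsilon_g(\omega\smile j^*\alpha)=\ell^2$ if and only if it is Zoll with prime length $\ell$.*

### Method

The mod 2 homology of the based loop space contains a distinguished sequence of classes $a_1,a_2,\dots$ The main step is a halving principle, Proposition 5.1. Roughly, it says that under an index hypothesis, if $a_{2s}$ cannot be pushed below length $t$, then $a_s$ cannot be pushed below length $t/2$. Repeated halving moves information from a common period of the geodesic flow down to the geodesics of lowest index.

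The halving principle goes in the opposite direction to the product inequalities of Goresky and Hingston [GH]. Its proof is a Borsuk–Ulam argument for the group generated by reversal and half-rotation of loops. Reversal has to enter, because Theorem A fails for Katok's non-reversible Finsler metrics. The $O(2)$-symmetry is already used in [RW]. Reversal and restriction to doubled loops also appear in recent work on the existence of infinitely many closed geodesics [O, CDZ]; we use no results from those two papers. From [RW] we use two general theorems, both in Lemma 4.2.

## 2. Conventions and standard facts

For $n=2$, Theorem A is [GG]. In §§2–7 we assume that $M$ is closed, simply connected and Besse, with $n\ge3$. Coefficients are $\mathbb F=\mathbb Z/2$ unless indicated otherwise.

By the theorem of Bott–Samelson and McCleary (see [B, Theorem 7.37] and [RW, Introduction]),
$$H^*(M;\mathbb Z)=\mathbb Z[x]/(x^{m+1}),\qquad \deg x=d\ge2,\qquad n=md .$$
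Put
$$N=n+d-2,\qquad \lambda_t=Nt-(n-1).$$
Thus $N\geq n$ and $\lambda_1=d-1$.

Let $\Omega\subset\Lambda$ be the space of loops based at a point $p$. Write $*$ for concatenation and
$$r\gamma(t)=\bar\gamma(t)=\gamma(-t),\qquad \tau\gamma(t)=\gamma(t+\tfrac12).$$
A bar also denotes the action of $r$ on chains.

**Morse theory.** A *closed geodesic* is a nonconstant critical point of $E$ on $\Lambda$, possibly iterated. Let $\phi_t$ be the geodesic flow on the unit tangent bundle $SM$. A *period* is a number $T>0$ with $\phi_T=\mathrm{id}$. Periods exist by Wadsley's theorem [Wa], so the lengths of closed geodesics form a discrete set.

The closed geodesics of length $t$ form a closed manifold $K_t\cong\operatorname{Fix}\phi_t$, and $E$ is Morse–Bott [Wi]. Crossing the level $t$ attaches the negative disc bundle of $K_t$, equivariantly under reparametrizations.

On $\Omega$ the energy may be degenerate. There we use the following fact. If all critical points between two regular levels have index at least $i_0$ and index plus nullity at most $i_1$, then the relative homology lies in degrees $[i_0,i_1]$. This follows by perturbing $E$ to a Morse function on a finite-dimensional approximation [Mi, §§16, 22].

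**Equivariant chains.** Let $G$ be a finite group and $C$ a chain complex of $\mathbb F[G]$-modules, bounded below. We write $H_G^*(C)$ for the hypercohomology of $G$ with coefficients in the dual complex. It is an $H^*(BG)$-module and is invariant under equivariant quasi-isomorphisms. It has a natural spectral sequence starting from $H^*(G;H^*(C))$. For singular chains, these are Borel cohomology and the Borel spectral sequence.

Cross products of chains are always shuffle products. With coefficients in $\mathbb F$ they are strictly natural, associative and symmetric.

Let $W^l$ be the cellular chain complex of $S^l$ with the antipodal action. It has basis $e_i,\bar e_i$ for $0\le i\le l$, with $\partial e_i=e_{i-1}+\bar e_{i-1}$. Triangulating the hemispheres symmetrically gives an equivariant quasi-isomorphism $W^l\to C_*(S^l)$ sending $e_0$ to a point.

Let $Z$ be a closed manifold with mod 2 fundamental cycle $z$, and let $\mathbb Z/2$ swap the factors of $Z\times Z$. The cycle $z\times z$ is invariant. It therefore defines an $H^*(B\mathbb Z/2)$-linear map
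$$\textstyle\int\colon H^*_{\mathbb Z/2}(Z\times Z)\to H^{*-2\dim Z}(B\mathbb Z/2).$$

**Lemma 2.1.** *If $\int\zeta\ne0$, then $\zeta$ restricts nontrivially to the equivariant cohomology of the diagonal.*

*Proof.* The action is free off the diagonal. Hence equivariant cohomology relative to the diagonal vanishes above degree $2\dim Z$. A class vanishing on the diagonal is thus torsion over the polynomial ring $H^*(B\mathbb Z/2)$, so $\int$ kills it. ∎

We also use Thom's theorem that every mod 2 homology class is represented by a map from a closed manifold.

## 3. Loop space homology and reversal

**Lemma 3.1.** *The Pontryagin algebra $H_*(\Omega)$ is commutative. It has a basis consisting of the classes $\theta^s$ $(s\ge0)$ and $a_s=a\theta^{s-1}$ $(s\ge1)$, where $\deg a=d-1$ and $\deg\theta=N$. In particular, $\deg a_s=\lambda_s$ and*
$$H_i(\Omega)=0\quad\text{for }\lambda_s<i<\lambda_s+n-1=sN. \tag{3.1}$$
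*If $\alpha_s,\beta_s$ are dual to $a_s,\theta^s$, then $\alpha_s=\alpha_1\beta_{s-1}$ and $\alpha_1^2=0$.*

*Proof.* If $m=1$, then $M$ is a homotopy sphere and $H_*(\Omega)=\mathbb F[a]$. Put $\theta=a^2$.

If $m\ge2$, the multiplicative Eilenberg–Moore spectral sequence converging to $H_*(\Omega)$ starts from
$$\operatorname{Ext}_{H^*(M)}(\mathbb F,\mathbb F)=\mathbb F[a,\theta]/(a^2).$$
The generators have Ext-degrees $1,2$ and total degrees $d-1,N$. Differentials raise Ext-degree and lower total degree by one, so they vanish on both generators. The spectral sequence collapses, which gives the basis. The products $a\theta$ and $\theta a$ are nonzero elements of a one-dimensional group, so they agree.

In both cases $a$ and $\theta$ are primitive. For $\theta$, this is because $\theta=a^2$ if $m=1$, and because $2(d-1)<N$ if $m\ge2$. The cup product formulas follow by duality. ∎

**Lemma 3.2.** *Each $a_s$ is nonzero in $H_*(\Lambda)$.*

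*Proof.* We show that $\alpha_s$ survives in the cohomology spectral sequence of the fibration $\mathrm{ev}\colon\Lambda\to M$, $\gamma\mapsto\gamma(0)$. The only possible differentials are $\mathrm d_{id}$ with $1\le i\le m$. The class $\mathrm d_{id}\alpha_s$ has fibre degree $(s-1)N-(i-1)d$. For $i\ge2$ this degree is negative or lies in a gap (3.1).

The fibration has a section, so $\mathrm d_d\alpha_1=0$. For $s\ge2$ we get $\mathrm d_d\alpha_s=\alpha_1\,\mathrm d_d\beta_{s-1}$. If $m\ge2$, then $\mathrm d_d\beta_{s-1}=0$ by (3.1). If $m=1$, then $\mathrm d_d\beta_{s-1}$ is a multiple of $x\otimes\alpha_{s-1}$, and $\alpha_1\alpha_{s-1}=0$. ∎

An *$s$-string* is a sequence of chains $c_i\in C_{\lambda_s+i}(\Omega)$, $0\le i\le n-1$, such that $c_0$ is a cycle representing $a_s$ and
$$\partial c_i=c_{i-1}+\bar c_{i-1}\qquad(1\le i\le n-1).$$
Reversal acts trivially on $H_*(\Omega)$, since each group has dimension at most one. Together with (3.1), this shows that every cycle representing $a_s$ extends to an $s$-string.

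**Proposition 3.3.** *For every $s$-string, the cycle $c_{n-1}+\bar c_{n-1}$ represents $\theta^s$.*

*Proof.* Write its class as $\epsilon_s\theta^s$, with $\epsilon_s\in\mathbb F$.

*Step 1: $\epsilon_s$ does not depend on the string.* Let $(c_i')$ be the sum of two $s$-strings. Starting with $y_{-1}=0$, use (3.1) to choose chains $y_i$ with
$$\partial y_i=c_i'+y_{i-1}+\bar y_{i-1}\qquad(0\le i\le n-2).$$
Then $z=c'_{n-1}+y_{n-2}+\bar y_{n-2}$ is a cycle. So $c'_{n-1}+\bar c'_{n-1}=z+\bar z$ is a boundary.

*Step 2: $\epsilon_{s+2}=\epsilon_s$.* Let the cycle $z$ represent $\theta$, and concatenate triples of loops on equal thirds of the interval. The reverse of $z*c_i*\bar z$ is $z*\bar c_i*\bar z$. Thus $(z*c_i*\bar z)$ is an $(s+2)$-string, and its final cycle represents $\epsilon_s\theta^{s+2}$.

It remains to treat $s=1,2$. We use the Borel spectral sequence
$$E_2=\mathbb F[w]\otimes H^*(\Omega)\ \Longrightarrow\ H^*_{\langle r\rangle}(\Omega),\qquad \deg w=1 .$$
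Its bottom row is never hit, because the constant loop is fixed. By (3.1), $\beta_s$ survives to $E_n$.

*Step 3: if $\mathrm d_n\beta_s\ne0$, then $\epsilon_s=1$.* Suppose $\epsilon_s=0$. Then the string extends by one more chain $c_n$, and $e_i\mapsto c_i$ defines an equivariant chain map $W^n\to C_{*+\lambda_s}(\Omega)$. The induced map of spectral sequences sends $\beta_s$ to $0$ and $w^n\alpha_s$ to $w^n$. The class $w^n$ is nonzero on the page $E_n$ for $S^n$. The only possible nonzero value of $\mathrm d_n\beta_s$ is $w^n\alpha_s$, so naturality gives $\mathrm d_n\beta_s=0$.

*Step 4: $\mathrm d_n\beta_1\ne0$.* Let $\Delta\subset M\times M$ be the diagonal. The first nonzero group of $H^*(M\times M,\Delta)$ is in degree $d$, and is spanned by $x\times1+1\times x$. This class therefore lifts to a class $y$ that is equivariant for the swap. The action is free off $\Delta$, so $w^{2n-d+1}y=0$.

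Pull $y$ back by the equivariant map
$$\Omega\times\big([0,\tfrac12],\{0,\tfrac12\}\big)\to(M\times M,\Delta),\qquad(\gamma,t)\mapsto(\gamma(t),\gamma(1-t)),$$
and desuspend. We obtain $\hat\alpha\in H^{d-1}_{\langle r\rangle}(\Omega)$ with $w^{2n-d+1}\hat\alpha=0$. Its value on $a$ is the value of $x$ on the $d$-cycle swept out by $a$. This is $1$ by the Hurewicz theorem. So $\hat\alpha$ lifts $\alpha_1$, and the element $w^{2n-d+1}\alpha_1$, of total degree $2n$, must be hit by a differential.

Suppose $\mathrm d_n\beta_1=0$. Then $\alpha_1$, $\beta_1$ and $\alpha_2=\alpha_1\beta_1$ are permanent cycles. Hence all rows below $2N$ consist of permanent cycles. Since $2n-1<2N$, nothing of total degree $2n$ is hit. This is a contradiction.

*Step 5: $\mathrm d_n\beta_2\ne0$.* By Step 4, on the page $E_{n+1}$ row $N$ is zero, and row $d-1$ is zero in all columns $\ge n$. So if $\mathrm d_n\beta_2=0$, then $\beta_2$ is a permanent cycle. It then lifts to a class $\hat\beta\in H^{2N}_{\langle r\rangle}(\Omega)$. After adding $w^{2N}$ if necessary, $\hat\beta$ vanishes on the constant loop.

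Represent $\theta$ by a map $h\colon Z\to\Omega$ from a closed manifold. Let $\zeta$ be the pullback of $\hat\beta$ by the equivariant map
$$Z\times Z\to\Omega,\qquad (q,q')\mapsto h(q)*\overline{h(q')}.$$
Then $\int\zeta=\langle\beta_2,\theta^2\rangle=1$. On the diagonal, however, the loops $h(q)*\overline{h(q)}$ shrink to the constant loop through $r$-fixed loops. So $\zeta$ vanishes there, contradicting Lemma 2.1.

Steps 3–5 give $\epsilon_1=\epsilon_2=1$, and Step 2 finishes the proof. ∎

## 4. Indices of closed geodesics

On an orientable manifold, the Morse index of a closed geodesic equals the Maslov-type index of its linearized flow in a periodic orthonormal normal frame [Li], [Lo]. The Maslov-type index is invariant under conjugation and under homotopy with fixed endpoints. It is additive under direct sums, and it equals $2\lceil\rho\rceil-1$ on the planar rotation path of total angle $2\pi\rho$.

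In our situation the linearized Poincaré map has finite order, so it is conjugate to an element of the diagonal torus of $U(n-1)$. The fundamental group of this torus surjects onto that of the symplectic group. Up to conjugation and homotopy, the linearized flow is therefore a direct sum of rotation paths.

We can thus assign to each closed geodesic $\gamma$ real numbers $\rho_1(\gamma),\dots,\rho_{n-1}(\gamma)$, with $\rho_i(\gamma^q)=q\rho_i(\gamma)$, such that
$$\operatorname{ind}\gamma+n-1=2\sum_i\lceil\rho_i(\gamma)\rceil,\qquad \dim K(\gamma)=1+2\,\#\{i:\rho_i(\gamma)\in\mathbb Z\}. \tag{4.1}$$
Here $K(\gamma)$ is the critical component containing $\gamma$.

If $T$ is a period, all $\rho_i$ are integers on the connected manifold $K_T\cong SM$, on which the index is constant. Every closed geodesic covers a prime one that has an iterate in $K_T$. So the ratio of $2\sum_i\rho_i(\gamma)$ to the length of $\gamma$ is a positive constant independent of $\gamma$. **We rescale the metric** so that
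$$2\sum_i\rho_i(\gamma)=N\cdot\operatorname{length}(\gamma). \tag{4.2}$$
We will show that every prime closed geodesic now has length $1$.

**Lemma 4.1.** *Let $\gamma$ be a closed geodesic of length $t$, and let $T$ be a period. If $t\neq T$, let $\gamma'$ be the closed geodesic with the same initial direction and length $|t-T|$.*

(a) *$\operatorname{ind}\gamma\ge\lambda_t$, with equality if and only if $t$ is a period.*

(b) *$\operatorname{ind}\gamma^2\le2\operatorname{ind}\gamma+n-1$.*

(c) *If $t>T$, then $\operatorname{ind}\gamma=NT+\operatorname{ind}\gamma'$.*

(d) *If $t<T$, then $\operatorname{ind}\gamma+\dim K(\gamma)=NT+1-\operatorname{ind}\gamma'$.*

*Proof.* All four statements follow from (4.1) and (4.2). In (a), equality means that all $\rho_i(\gamma)$ are integers. This means $\dim K(\gamma)=2n-1$, that is, $\operatorname{Fix}\phi_t=SM$. For (b), use $\lceil2\rho\rceil\le2\lceil\rho\rceil$. In (c), the numbers $\rho_i(\gamma)-\rho_i(\gamma')$ are integers with sum $NT/2$. In (d), the same is true of the numbers $\rho_i(\gamma)+\rho_i(\gamma')$. ∎

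**Lemma 4.2.** *Exactly one critical component of positive length has index at most $d-1$. This component, denoted $K_{\min}$, has index $d-1$.*

*Proof.* We use two results of Radeschi and Wilking.

- [RW, Theorem B]: on an orientable Besse manifold, the negative bundle is orientable along a loop of closed geodesics if and only if the corresponding loop of holonomies is null-homotopic in $SO(n)$.
- [RW, Theorem D]: on a simply connected Besse manifold, $E$ is perfect for $H^*_{S^1}(\Lambda,M;\mathbb Q)$.

We first show that all negative bundles are orientable, whether or not $M$ is spin. A loop in a critical component sweeps out a torus $f\colon \mathbb T^2\to M$. For some $q\geq1$, the $q$-fold iterates form a loop in $K_T\cong SM$, where $T$ is a period. Since $SM$ is simply connected, $qf_*[\mathbb T^2]=0$. The group $H_2(M;\mathbb Z)$ is torsion-free, so $f_*[\mathbb T^2]=0$. Hence $f^*TM$ is spin, and the loop of holonomies lifts to a loop in $\mathrm{Spin}(n)$. It is therefore null-homotopic.

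Perfectness now gives
$$H^*_{S^1}(\Lambda,M;\mathbb Q)\cong\bigoplus_KH_{S^1}^{*-\operatorname{ind}K}(K;\mathbb Q),$$
summed over the critical components of positive length. The pair $(\Lambda,M)$ fibres over $M$ with fibre $(\Omega,p)$. So its first nonzero rational cohomology group, ordinary or equivariant, is $\mathbb Q$ in degree $d-1$. The lemma follows. ∎

## 5. The halving principle

For a real number $t>0$ and an integer $s\ge1$, let $Q(t,s)$ be the conjunction of the following two statements.

- **(Q1)** Every closed geodesic of length at least $t$ has index at least $\lambda_s$.
- **(Q2)** Some $r$-invariant class $\eta\in H^{\lambda_s}(\Lambda,\Lambda^{<t})$ satisfies $\langle\eta,a_s\rangle=1$.

By Morse theory, (Q1) implies $H^i(\Lambda,\Lambda^{<t})=0$ for $i<\lambda_s$. Likewise, (Q2) implies that some closed geodesic of length at least $t$ has index at most $\lambda_s$.

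**Proposition 5.1.** *$Q(t,2s)$ implies $Q(t/2,s)$.*

*Proof.* Since $\lambda_{2s}=2\lambda_s+n-1$, statement (Q1) for $(t/2,s)$ follows from Lemma 4.1(b). We prove (Q2).

Let $G=\langle r,\tau\rangle\cong(\mathbb Z/2)^2$. Write $H^*(BG)=\mathbb F[w,b]$, where $w,b$ is the basis dual to $r,\tau$.

*Step 1: an equivariant lift.* The class given by $Q(t,2s)$ is invariant under $r$. It is also invariant under $\tau$, which is homotopic to the identity through rotations. The cohomology of $(\Lambda,\Lambda^{<t})$ vanishes in lower degrees, so the class lifts to
$$\eta\in H_G^{\lambda_{2s}}(\Lambda,\Lambda^{<t}).$$

We claim that for each $t'>t$, a power of $w$ annihilates $H_G^*(\Lambda^{<t'},\Lambda^{<t})$. Neither $r$ nor $r\tau$ fixes a closed geodesic, since its velocity would then vanish at a fixed point of the reflection. So for each critical level $K$ of positive length, $r$ acts freely on the compact space $K/\tau$. Hence $K$ maps equivariantly to a sphere on which $\tau$ acts trivially and $r$ antipodally. It follows that $w$ is nilpotent in $H_G^*(K)$. Only finitely many critical levels lie in $[t,t')$, and the claim follows.

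*Step 2: a product of two spheres.* Represent $a_s$ by a map $h\colon Z\to\Omega$ from a closed $\lambda_s$-manifold with fundamental cycle $z$. Extend $c_0=h_\#z$ to an $s$-string. This gives an equivariant chain map
$$f\colon W^{n-1}\to C_{*+\lambda_s}(\Omega),\qquad e_i\mapsto c_i .$$
Define
$$F\colon W^{n-1}\otimes W^{n-1}\to C_{*+2\lambda_s}(\Lambda),\qquad F(e\otimes e')=f(e)*f(e').$$

Put $S=S^{n-1}$, and let $G$ act on $S\times S$ by
$$\tau(v,v')=(v',v),\qquad r(v,v')=(-v',-v).$$
It acts correspondingly on $W^{n-1}\otimes W^{n-1}$. For based loops we have $\tau(\gamma*\gamma')=\gamma'*\gamma$ and $r(\gamma*\gamma')=\bar\gamma'*\bar\gamma$. So $F$ is $G$-equivariant.

The cross product gives an equivariant quasi-isomorphism $W^{n-1}\otimes W^{n-1}\to C_*(S\times S)$. It sends $e_0\otimes e_0$ to a point $(v,v)$. We may therefore regard $F^*\eta$ as a class
$$\xi\in H_G^{\lambda_{2s}-2\lambda_s}(S\times S)=H_G^{n-1}(S\times S).$$
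By Proposition 3.3,
$$\langle\xi,[\{v\}\times S]\rangle=\langle\eta,a_s\theta^s\rangle=\langle\eta,a_{2s}\rangle=1 .$$
In particular $\xi\ne0$. The image of $F$ is supported in some $\Lambda^{<t'}$, so by Step 1 a power of $w$ annihilates $\xi$.

*Step 3: $\xi$ is the class of the diagonal.* Let $D$ be the diagonal of $S\times S$ and $A$ the antidiagonal. The element $r$ fixes $A$ pointwise, so
$$H_G^*(A)=\mathbb F[w]\otimes H^*_{\langle\tau\rangle}(A).$$
Multiplication by $w$ is injective on this group. Hence $\xi|_A=0$.

The complement of $D$ deformation retracts equivariantly onto $A$. So $\xi$ comes from
$$H_G^{n-1}\big(S\times S,(S\times S)\setminus D\big)\cong H_G^0(D)=\mathbb F.$$
Being nonzero, $\xi$ is the image of the equivariant Thom class of $D$.

The involution $\tau$ fixes $(v,v)$ and acts by $-1$ on the normal space to $D$ there. The restriction of $\xi$ to this point and to the subgroup $\langle\tau\rangle$ is therefore $b^{n-1}$.

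*Step 4: restriction to doubled loops.* Let $\zeta\in H^*_{\langle\tau\rangle}(Z\times Z)$ be the pullback of $\eta$ by $(q,q')\mapsto h(q)*h(q')$. This map sends $z\times z$ to $c_0*c_0=F(e_0\otimes e_0)$. So Step 3 says that $\int\zeta=b^{n-1}$. By Lemma 2.1, $\zeta$ is nonzero on the diagonal of $Z\times Z$.

Consider the doubling map
$$\psi\colon(\Lambda,\Lambda^{<t/2})\to(\Lambda,\Lambda^{<t}),\qquad\gamma\mapsto\gamma^2 .$$
It is $G$-equivariant if we let $\tau$ act trivially on its domain. Thus
$$\psi^*\eta=\sum_ib^{\lambda_{2s}-i}\,\hat\eta_i,\qquad \hat\eta_i\in H^i_{\langle r\rangle}(\Lambda,\Lambda^{<t/2}).$$
The underlying ordinary classes $\eta_i$ are $r$-invariant. The restriction of $\zeta$ to the diagonal is
$$\sum_ib^{\lambda_{2s}-i}\,h^*\eta_i\neq0 .$$

The terms with $i>\lambda_s$ vanish because $\dim Z=\lambda_s$. The terms with $i<\lambda_s$ vanish by (Q1) for $(t/2,s)$. Therefore $h^*\eta_{\lambda_s}\ne0$. Since $h$ takes values in $\Omega$ and $a_s$ spans $H_{\lambda_s}(\Omega)$, we conclude that $\langle\eta_{\lambda_s},a_s\rangle=1$. ∎

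## 6. Starting the induction at a period

Given a period $T$, choose $\varepsilon>0$ smaller than the injectivity radius, and so small that $T$ is the only length of a closed geodesic in $[T-\varepsilon,T+\varepsilon]$. Put
$$\Lambda^\pm=\Lambda^{<T\pm\varepsilon},\qquad\Omega^\pm=\Omega\cap\Lambda^\pm .$$

**Lemma 6.1.** *With this notation:*

(a) *$H_i(\Omega^-)=0$ for $i>\lambda_T$.*

(b) *$H_i(\Omega,\Omega^-)=0$ for $\lambda_T<i<NT$.*

(c) *In degree $\lambda_T$, each of the pairs $(\Omega^+,\Omega^-)$, $(\Omega,\Omega^-)$, $(\Lambda^+,\Lambda^-)$, $(\Lambda,\Lambda^-)$ has homology $\mathbb F$. The inclusions between them induce isomorphisms in this degree.*

*Proof.* Along a closed geodesic of length $T$, all normal Jacobi fields are periodic. So every periodic vector field along it is the sum of a field vanishing at the base point and an element of the kernel of the Hessian. The index in $\Omega$ therefore equals the index in $\Lambda$, which is $\lambda_T$.

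By the Morse index theorem, every unit speed geodesic from $p$ has $\lambda_T$ conjugate points in $(0,T)$, counted with multiplicity. It also has a conjugate point of multiplicity $n-1$ at time $T$. Consequently, the critical points of $E|_\Omega$ are as follows.

- Those of length less than $T$ have index plus nullity at most $\lambda_T$.
- Those of length $T$ form a nondegenerate critical sphere $S^{n-1}$ of index $\lambda_T$.
- Those of length greater than $T$ have index at least $\lambda_T+n-1=NT$.

No length other than $T$ occurs in $[T-\varepsilon,T+\varepsilon]$, because $\exp_p(tv)=\exp_p((t-T)v)$ for unit vectors $v$. This proves (a) and (b).

In $\Lambda$ as well, critical points of length greater than $T$ have index at least $NT$, by Lemma 4.1(c). Since $NT\ge\lambda_T+2$, replacing $\Omega^+$ by $\Omega$, or $\Lambda^+$ by $\Lambda$, does not change the relative homology in degree $\lambda_T$.

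Finally, $H_{\lambda_T}(\Omega^+,\Omega^-)$ and $H_{\lambda_T}(\Lambda^+,\Lambda^-)$ are each generated by a negative disc through a single geodesic. The indices agree, so the same disc serves for both. This proves (c). ∎

**Lemma 6.2.** *Some positive integer is a period.*

*Proof.* Let $T$ be a period. By Lemma 6.1(a) and (b), $H_i(\Omega)$ vanishes in the $n-2\ge1$ consecutive positive degrees $\lambda_T<i<NT$. By Lemma 3.1, the maximal runs of vanishing degrees have lengths $d-2$ and $n-2$, alternately. If $m\ge2$, then $d<n$, so $NT$ is a multiple of $N$. If $m=1$, then $NT$ is a multiple of $n-1=N/2$. In both cases the period $2T$ is an integer. ∎

**Proposition 6.3.** *If the integer $k$ is a period, then $Q(k,k)$ and $Q(k+\varepsilon,k+1)$ hold.*

*Proof.* We use the notation above with $T=k$.

*Proof of $Q(k,k)$.* Statement (Q1) follows from Lemma 4.1(a). We claim that $a_k\ne0$ in $H_{\lambda_k}(\Omega,\Omega^-)$.

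Otherwise $a_k$ is represented by a cycle $c_0$ in $\Omega^-$. By Lemma 6.1(b), the map $H_{\lambda_k}(\Omega^-)\to H_{\lambda_k}(\Omega)$ is injective. So $c_0+\bar c_0$ bounds in $\Omega^-$. By Lemma 6.1(a), $c_0$ then extends to a $k$-string inside $\Omega^-$, and $c_{n-1}+\bar c_{n-1}$ is a boundary. This contradicts Proposition 3.3.

By Lemma 6.1(c), $a_k$ therefore generates
$$H_{\lambda_k}(\Lambda,\Lambda^{<k})\cong H_{\lambda_k}(\Lambda,\Lambda^-)=\mathbb F.$$
The dual generator is necessarily $r$-invariant, which proves (Q2).

*Proof of $Q(k+\varepsilon,k+1)$.* Put $\lambda=\lambda_{k+1}=Nk+d-1$. For $t>k$, the components of $K_t$ correspond bijectively to those of $K_{t-k}$. By Lemmas 4.1(c) and 4.2, all components of length greater than $k$ have index at least $\lambda$, and exactly one has index $\lambda$. This gives (Q1) and
$$\dim H_\lambda(\Lambda,\Lambda^+)\le1.$$
As before, it now suffices to show that $a_{k+1}$ is nonzero in this group.

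Suppose instead that $a_{k+1}$ is the image of some $y\in H_\lambda(\Lambda^+)$. By Lemma 3.2, $y\ne0$.

By Lemmas 4.1(d) and 4.2, every nonconstant critical component in $\Lambda^-$ has index plus dimension at most $Nk+2-d<\lambda$. The constant loops have dimension $n<\lambda$. So $H_\lambda(\Lambda^-)=0$, and $y$ has nonzero image in
$$H_\lambda(\Lambda^+,\Lambda^-)\cong H_N(SM).$$

Since $H^{N-(n-1)}(M)=H^{d-1}(M)=0$, the Gysin sequence shows that $H^N(M)\to H^N(SM)$ is onto. The Thom isomorphism commutes with cap products by classes from $M$. Hence there is $\sigma\in H^N(M)$ such that $\mathrm{ev}^*\sigma\frown y$ is nonzero in $H_{\lambda_k}(\Lambda^+,\Lambda^-)$. By Lemma 6.1(c), it remains nonzero in $H_{\lambda_k}(\Lambda,\Lambda^-)$.

But there it equals the image of $\mathrm{ev}^*\sigma\frown a_{k+1}$. That class is zero, because $a_{k+1}$ is carried by a fibre of $\mathrm{ev}$. This is a contradiction. ∎

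## 7. Proof of Theorem A

Let $k$ be the least positive integer that is a period. It exists by Lemma 6.2.

**The integer $k$ is odd.** If $k$ were even, Propositions 6.3 and 5.1 would give $Q(k/2,k/2)$. There would then be a closed geodesic $\gamma$ of length $t\ge k/2$ with
$$\lambda_{k/2}\ge\operatorname{ind}\gamma\ge\lambda_t\ge\lambda_{k/2}.$$
By the equality case of Lemma 4.1(a), $t=k/2$ would be a period. This contradicts the choice of $k$.

**The number $1$ is a period.** Since $k$ is odd, it divides $2^e-1$ for infinitely many $e$. For each such $e$, the integer $2^e-1$ is a period. Proposition 6.3 gives $Q(2^e-1+\varepsilon,\,2^e)$ for some $\varepsilon>0$. Applying Proposition 5.1 $e$ times, we obtain $Q(t_e,1)$ with $t_e>1-2^{-e}$.

So some closed geodesic of length greater than $1-2^{-e}$ has index at most $\lambda_1=d-1$. By Lemma 4.2 it lies in $K_{\min}$. Letting $e\to\infty$, we see that the length $\ell$ of the geodesics in $K_{\min}$ is at least $1$. Then
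$$\lambda_1=\operatorname{ind}K_{\min}\ge\lambda_\ell\ge\lambda_1 .$$
By Lemma 4.1(a), $\ell=1$ and this number is a period. In particular, $K_{\min}=K_1\cong SM$.

**No closed geodesic is shorter.** A prime closed geodesic $\gamma$ has length $1/q$ for some integer $q\geq1$. Iteration does not decrease the index, so
$$\operatorname{ind}\gamma\le\operatorname{ind}\gamma^q=d-1.$$
By Lemma 4.2, $\gamma\in K_{\min}$. Thus $q=1$. ∎

## 8. The min–max characterizations

In this section $n\geq2$, and the metric is not rescaled.

**Proof of Theorem B.** Clearly (2) implies (3).

*(3) implies (1).* The reduction to the Besse case follows the Lusternik–Schnirelmann argument of [MS, GGM]. Let $\ell$ be the common value, and let $K\cong\operatorname{Fix}\phi_\ell$ be the compact critical set at that level.

Suppose $u^{n-1}$ vanished on an invariant open neighbourhood $U$ of $K$. For small $\varepsilon>0$, the class $\kappa$ vanishes on $(\Lambda^{<\ell-\varepsilon},M)$. So $u^{n-1}\kappa$ would vanish on $(U\cup\Lambda^{<\ell-\varepsilon},M)$. The negative gradient flow deforms $\Lambda^{<\ell+\varepsilon}$ equivariantly into this union. This contradicts $c_g(u^{n-1}\kappa)=\ell$.

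By continuity of Čech cohomology, it follows that $u^{n-1}\ne0$ in $\check H^*_{S^1}(K;\mathbb Q)$. The class $u$ is nilpotent there, since $K$ is compact and all stabilizers are finite. Take $j\ge n-1$ maximal with $u^j\ne0$. The Gysin sequence gives $\check H^{2j+1}(K;\mathbb Q)\ne0$.

A proper closed subset of the connected $(2n-1)$-manifold $SM$ has no Čech cohomology in degrees $\ge2n-1$. So $\operatorname{Fix}\phi_\ell=SM$. Thus $g$ is Besse, and it is Zoll by Theorem A.

*(1) implies (2).* Let $\ell$ be the prime length. The nonconstant critical manifolds are the $K_{j\ell}\cong SM$, $j\geq1$. Formula (4.1), which also holds for $n=2$, shows that their indices increase in steps of at least two.

Put $i_1=\operatorname{ind}K_\ell$. In degrees at most $i_1$, the cohomology of $(\Lambda,M)$ is that of the negative disc bundle of $K_\ell$ relative to its boundary. This holds with any coefficients, and also equivariantly.

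On the other hand, as in Lemma 4.2, the first nonzero cohomology group of $(\Lambda,M)$ over any field is one-dimensional and lies in degree $d-1$. Using $\mathbb F$ we get $i_1=d-1$. Using $\mathbb Q$ we see that the negative bundle is orientable.

A nonzero equivariant class $\kappa$ of lowest degree therefore restricts to a nonzero multiple of the Thom class in
$$H^*_{S^1}(\Lambda^{<\ell+\varepsilon},M;\mathbb Q)\cong H^{*-i_1}(SM/S^1;\mathbb Q).$$
The quotient $SM/S^1$ is a closed symplectic manifold of dimension $2n-2$, and $u$ is a nonzero multiple of its symplectic class. So both $\kappa$ and $u^{n-1}\kappa$ are nonzero on $(\Lambda^{<\ell+\varepsilon},M)$. Both vanish on $(\Lambda^{<\ell},M)$, which contains no closed geodesic. Hence $c_g(\kappa)=c_g(u^{n-1}\kappa)=\ell$. ∎

**Proof of Corollary C.** Two lemmas of [MS] hold without the spin hypothesis. By [MS, Lemma 5.4], if $g$ is Zoll with prime length $\ell$, then both min–max values equal $\ell^2$. By [MS, Lemma 5.2], if the two values coincide, then $g$ is Besse. In the latter case $g$ is Zoll by Theorem A, and [MS, Lemma 5.4] identifies the common value as the square of the prime length. ∎
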